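\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Con}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathbb{X}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Real zeros of a typical Fekete polynomial]{The number and location of the real zeros of a typical Fekete polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11L40, 11M06, 26C10; Secondary 30C15.}
\keywords{Fekete polynomials, quadratic characters, fourth moment, random Euler products.}

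\begin{abstract}
Let $N_D$ be the number of zeros in $(0,1)$ of the Fekete polynomial of a fundamental discriminant $D$. Klurman, Lamzouri and Munsch showed that $N_D\gg\log\log D/\log\log\log\log D$ for almost all $D>0$. We prove unconditionally that
\[N_D=\log|D|\,(\log\log|D|)^{O(1)}\]
for almost all $D$, so that the upper and lower bounds agree up to a power of $\log\log|D|$. With the same precision, we show that the zeros $z$ are evenly spread with respect to $-\log(1-z)$ in intervals as short as a power of $\log\log|D|$, away from the point $1-z=|D|^{-1/2}$. The proofs rest on weighted fourth moments of quadratic character sums of length almost $|D|^{1/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to count the real zeros of the Fekete polynomial
\[F_D(z):=\sum_{n=1}^{|D|-1}\chi_D(n)z^n\]
for a typical fundamental discriminant $D\ne1$. We write $N_D$ for the number of its zeros in $(0,1)$, counted with multiplicity. Interest in $N_D$ goes back to Fekete, who noticed that $L(s,\chi_D)$ has no positive zero when $N_D=0$. Baker and Montgomery \cite{BaMo} proved that $N_D$ exceeds any fixed bound for almost all $D$, and they predicted its size (see also \cite{CGPS}).

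\begin{Con}[Baker--Montgomery]\label{conj}
We have $N_D\asymp\log\log|D|$ for almost all $D$.
\end{Con}

\subsection{Upper and lower bounds on the number of real zeros}
Let $\log_k$ be the $k$-fold logarithm. The main theorem of Klurman, Lamzouri and Munsch \cite{KLM} states that, for fixed $0<\alpha<1/20$ and $A\ge1$, all but $O(x\exp(-(\log_3x)^A))$ fundamental discriminants $0<D\le x$ are such that $F_D$ has $\gg\log_2D/\log_4D$ zeros in
\begin{equation}\label{KLMint}
\big(1-e^{-(\log D)^{\alpha/100}},\,1-e^{-(\log D)^{\alpha}}\big).
\end{equation}
In the other direction, $N_D\ll|D|^{1/2}$ by a theorem of Borwein, Erd\'elyi and K\'os \cite{BEK}, and it is shown in \cite{KLM} that $N_D\le x^{1/4+o(1)}$ for $x^{1-o(1)}$ discriminants up to $x$. Lamzouri and Nath \cite{LN} have nearly settled the companion conjecture on the real zeros of $L'(s,\chi_D)$, but this gives no upper bound for $N_D$. Our first result determines $N_D$ up to a power of $\log_2|D|$.

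\begin{thm}\label{Main}
There is an absolute constant $C$ with the following property. Let $x$ be large and $\log_2x\le Q\le(\log x)^{1/C}$. Then all but $O(x/Q)$ fundamental discriminants $|D|\le x$ satisfy
\[Q^{-C}\log x\le N_D\le Q^{C}\log x.\]
\end{thm}

Thus $N_D=\log|D|\,(\log_2|D|)^{O(1)}$ for almost all $D$, and Conjecture \ref{conj} is false. To this precision $F_D$ has as many real zeros as a polynomial with independent random signs \cite{EO}.

\subsection{The location of the zeros}
The same precision is available in short ranges.

\begin{thm}\label{Local}
Let $C$, $x$ and $Q$ be as in Theorem \ref{Main}. Let $I\subset[0,\log x]$ be an interval of length $|I|\ge Q^C$, at distance at least $(\log x)/Q$ from $\frac12\log x$. For all but $O(x/Q)$ fundamental discriminants $|D|\le x$, the number of zeros $z\in(0,1)$ of $F_D$ with $-\log(1-z)\in I$ lies between $Q^{-C}|I|$ and $Q^C|I|$.
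\end{thm}

Taking $Q=\log_2x$ in the two theorems gives the following.

\begin{cor}
Fix $0\le a<b\le1$. For almost all $D$, the polynomial $F_D$ has
\begin{itemize}
\item[1.] $(\log|D|)^b(\log_2|D|)^{O(1)}$ zeros in $\big(1-e^{-(\log|D|)^a},1-e^{-(\log|D|)^b}\big)$;
\item[2.] $\log|D|\,(\log_2|D|)^{O(1)}$ zeros in $\big(1-|D|^{-a},1-|D|^{-b}\big)$.
\end{itemize}
In particular, the interval \eqref{KLMint} contains $(\log D)^{\alpha}(\log_2D)^{O(1)}$ zeros.
\end{cor}

\begin{rem}\
\begin{itemize}
\item The lower bounds count sign changes, and the upper bounds count zeros with multiplicity.
\item When $Q$ is a small power of $\log x$, we obtain $(\log x)^{1-\ep}\le N_D\le(\log x)^{1+\ep}$ with $O(x(\log x)^{-c(\ep)})$ exceptions. This exceptional set is smaller than those in \cite{KLM}.
\item We expect the exact order of $N_D$ to be $\log|D|$, but we do not prove this. Fourth moments bound the probability of a cluster of $M$ zeros by about $1/M$, which just fails to be summable. We have not tried to optimize $C$.
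\end{itemize}
\end{rem}

\section{Outline of the proofs}

\subsection{Proof ideas of Theorems \ref{Main} and \ref{Local}}
At $z=\exp(-e^{-u})$ the polynomial $F_D$ is a smoothed character sum of length $e^u$. By the functional equation it is enough to treat $u\le\frac12\log x$. We reduce both bounds to showing that the twisted sums $\sum_{n\approx e^v}\chi_D(n)n^{-1/2-it}$ cannot be small for all $t\in[T,2T]$. For the upper bound, a cluster of slightly more than $T$ zeros makes all these sums tiny. For the lower bound, if $F_D$ keeps its sign on a long range, then the sums with $t\in[1,2]$ are dominated by those with $t=0$, which turn out to be typically smaller.

We need the probability of a cluster to be about $1/T$. A plain fourth moment loses a factor $\log x$ here, because of rare large values of the Euler product. We remove these with a barrier weight. The use of barriers and of conditioning on small primes comes from Arguin, Belius and Harper \cite{ABH} and from Harper \cite{Harper1}, who carried such arguments over to characters in \cite{Harper2}. The special role of the frequency $t=0$ in the random model is studied in \cite{AGH}.

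To pass from the model to characters we use Soundararajan's form of Poisson summation \cite{Sound}. The factor $x^{\ep}$ in Heath-Brown's large sieve \cite{HB} is too large for our dual sums. It has recently been removed on dyadic ranges \cite{Dyadic}, but we do not use that result. We use instead the inflation argument of Li \cite{Li}, which Shen and Stucky \cite{SS} adapted to Dirichlet characters. Proposition \ref{Li} is a variant of their large sieve estimate, with a smaller power of the logarithm when $t$ is large.

When $e^v$ is very close to $\sqrt x$, there is no room for a weight in the fourth moment. There we use only that the squared sums at different frequencies are almost uncorrelated. This suffices once they are known to be uniformly integrable. We prove uniform integrability by extracting a prime factor of medium size, in the spirit of \cite{MR}.

\subsection{Notation and conventions}
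Put $\ell=\log x$ and $\ell_2=\log\ell$, so that $\ell_2\le Q\le\ell^{1/C}$. We fix a large absolute constant $B$, and take $C$ large in terms of $B$. Exponents written $O(1)$ do not depend on $B$. Set
\[k_0=\lceil2B\log Q\rceil,\qquad\lambda=e^{k_0}\asymp Q^{2B},\qquad z_0=e^{\lambda},\qquad V_0=Q^{200B}.\]
A quantity is \emph{negligible} if it is $O_A(\ell^{-A})$ for every $A$. An example is $e^{-cQ^2}$.

Let $f$ be completely multiplicative on the odd integers, with values in $\{0,\pm1\}$. Define
\[\LL(s)=(1-2^{1/2-s})\sum_{n\text{ odd}}\frac{f(n)}{n^{1/2+s}}=\sum_{n\ge1}\frac{c(n)}{n^{1/2+s}}.\]
Let $\LL_z(s)$ be the part of this Euler product with $p\le z$, and put $R_z=\LL/\LL_z$. Our basic sums are
\[S_h(v,t)=\sum_{n\ge1}\frac{c(n)}{n^{1/2+it}}e^{-(\log n-v)^2/h^2}=\frac1{2\pi i}\int\LL(s)W_{h,v,t}(s)\,ds,\]
where
\[W_{h,v,t}(s)=\sqrt\pi\,h\exp\big(h^2(s-it)^2/4+v(s-it)\big).\]
We write $S=S_1$, and note that $\overline{S_h(v,t)}=S_h(v,-t)$.

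We average over $f$ in two ways. For $d\in\mathbb Z$ let $\psi_d(n)=(\frac dn)$. The symbols $\ex_X$ and $\pr_X$ refer to $f=\psi_d$, each $d$ having mass $X^{-1}e^{-\pi d^2/X^2}$. Thus a set of discriminants $|D|\le x$ of $\pr_x$-measure $\eta$ has $O(\eta x)$ elements. For $f=\psi_D$ we have
\[\LL(s)=e_D(s)L(\tfrac12+s,\chi_D),\qquad e_D(s)=(1-2^{1/2-s})(1-\chi_D(2)2^{-1/2-s}).\]

The symbols $\ex$ and $\pr$ refer to the \emph{model} $f=\X$. Here the $\X(p)$ are independent and symmetric, and vanish with probability $1/p$. In the model $\LL(s)$ converges for $\Re s>0$, almost surely and in every $L^q$. We write $\ex(\,\cdot\mid z)$ for the expectation conditional on $(\X(p))_{p\le z}$. A random variable in the model is negligible if each of its $L^q$ norms, $q<\infty$, is.

Finally, $r_0$ denotes the squarefree number for which $r/r_0$ is a square, and $\omega(r)$ the number of primes dividing $r$.

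\section{Mean values of real character sums}

\subsection{Poisson summation}
For odd $n$ we have, by \cite[Lemma 2.3 and the proof of Lemma 2.6]{Sound},
\begin{equation}\label{Poisson}
\ex_Xf(n)=\frac1n\sum_{k\in\mathbb Z}g_k(n)e^{-\pi k^2X^2/n^2}.
\end{equation}
Here $g_k$ is multiplicative and, if $p^\alpha\|k$ (with $\alpha=\infty$ for $k=0$) and $\beta\ge1$,
\[g_k(p^\beta)=\begin{cases}\varphi(p^\beta)&\beta\le\alpha,\ \beta\text{ even},\\-p^\alpha&\beta=\alpha+1\text{ even},\\ \big(\frac{kp^{-\alpha}}p\big)p^{\alpha+1/2}&\beta=\alpha+1\text{ odd},\\0&\text{otherwise}.\end{cases}\]
The term $k=0$ equals $\ex\X(n)$. In particular,
\begin{equation}\label{orth}
\ex_xf(n)=\ex\X(n)+O(e^{-x/n})\qquad(n\le x).
\end{equation}

We shall need to remove smooth multipliers. Let $\phi$ be a Schwartz function on $\mathbb R^j$ and $f=\psi_D$. For every $A$,
\begin{multline}\label{Gabor}
\int\phi(\boldsymbol\tau-\mathbf t)\prod_{\nu\le j}\LL(i\tau_\nu)e^{iv_\nu\tau_\nu}\,d\boldsymbol\tau\\
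\ll\|\phi\|\iint\frac{\prod_\nu|S(v_\nu+b_\nu,t_\nu+a_\nu)|}{(1+|\mathbf a|+|\mathbf b|)^A}\,d\mathbf a\,d\mathbf b,
\end{multline}
where $\|\phi\|$ is a Schwartz seminorm depending on $A$. To see this, write
\[\phi(\boldsymbol\tau)=(2\pi)^{-j/2}\int\big[\phi(\boldsymbol\tau)e^{-|\boldsymbol\tau-\mathbf a|^2/4}\big]e^{-|\boldsymbol\tau-\mathbf a|^2/4}\,d\mathbf a\]
and apply Fourier inversion to the bracket. Define
\[\M(K,t)=\sup_{v\in\mathbb R}\frac1K\sum_{K/2<|D|\le K}|S(v,t;\psi_D)|^4,\qquad\gamma(w)=\tfrac12\pi^{-w/2}\Gamma(w/2).\]

\begin{lem}\label{Decomp}
Let $X\ge1$, $j\in\{2,4\}$, $h>0$ and $0<\sigma\le1/20$, and let $r\ge1$ be odd. For real $v_\nu,t_\nu$ put $\TT=2+1/h+\max|t_\nu|$, $K_0=e^{v_1+\dots+v_j}/X$ and $W_\nu(s)=(1-2^{1/2-s})W_{h,v_\nu,t_\nu}(s)$. Then
\[\ex_X\Big(f(r)\prod_{\nu\le j}S_h(v_\nu,t_\nu)\Big)=\mathcal I(0)+\frac1{2\pi i}\int_{(\sigma)}\frac{\gamma(w)\zeta(2w)}{X^w}\mathcal I(w)\,dw+O\Big(\frac{\TT^4}{\sqrt X}\Big)+\mathcal N.\]
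Here $\mathcal I(0)$ is the corresponding expectation in the model, and
\[\mathcal I(w)=\int_{\Re s_\nu=\sigma+1/\ell}U_r(\mathbf s,w)\prod_{\nu\le\nu'}\zeta(1+s_\nu+s_{\nu'})\prod_\nu\frac{\zeta(1+s_\nu-w)}{\zeta(1+s_\nu+w)}W_\nu(s_\nu)\frac{ds_\nu}{2\pi i}.\]
When all real parts are at most $\sigma_0\le1/10$ in absolute value, $U_r$ is holomorphic and $U_r\ll e^{O(\omega(r))}r_0^{\sigma_0-1/2}$. Finally, for every $A$, with $K$ running over powers of $2$,
\[\mathcal N\ll_Ar^4e^{O(h^2+1/h)}\TT\sqrt{\frac{K_0}X}\sum_K\min\Big(\frac{K^{1/4}}{K_0^{1/4}},\frac{K_0^{5/2}}{K^{5/2}}\Big)\sup_{\nu,\,a\in\mathbb R}\frac{1+\M(K,t_\nu+a)}{(1+|a|)^A}.\]
\end{lem}

\begin{proof}
Expand the sums and apply \eqref{Poisson} with $n=rn_1\cdots n_j$. Since $\gamma$ is the Mellin transform of $e^{-\pi u^2}$, the term $k\ne0$ is
\begin{equation}\label{termk}
\frac1{(2\pi i)^{j+1}}\int\frac{\gamma(w)}{(|k|X)^w}Z_k(\mathbf s,w)\prod_\nu W_\nu(s_\nu)\,d\mathbf s\,dw,\qquad Z_k=\sum_{n_\nu\text{ odd}}\frac{g_k(n)n^{w-1}}{\prod n_\nu^{1/2+s_\nu}},
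\end{equation}
where $\Re w>0$ and $\Re s_\nu>\Re w+1/2$.

\emph{Square $k$.} The formula for $g_k$ gives
\[n^{w-1}\sum_{l\ge1}g_{l^2}(n)l^{-2w}=\zeta(2w)\kappa_w(n),\]
where $\kappa_w$ is multiplicative, and $\kappa_w(p^\beta)$ equals $1-1/p$ for even $\beta>0$ and $(p^w-p^{-w})p^{-1/2}$ for odd $\beta$. Comparing Euler factors shows that $\sum\kappa_w(n)\prod n_\nu^{-1/2-s_\nu}$ is the product of zeta functions in $\mathcal I(w)$, times a function $U_r$ as described. Since $\kappa_0(n)=\ex\X(n)$, the model term is $\mathcal I(0)$.

Move $w$ from $\Re w=1$ to $\Re w=\sigma$, and then move the $s_\nu$. We cross only the pole $w=1/2$. There $\kappa_{1/2}(n)=\varphi(n)/n$, so the series is $\prod\zeta(\frac12+s_\nu)$ times a function which is holomorphic and bounded for $\Re s_\nu\ge0$. As $W_\nu(1/2)=0$, in this residue we may move to $\Re s_\nu=0$. This gives $O(\TT^4X^{-1/2})$.

\emph{Non-square $k$.} Write $4k=Dl^2$ and $\xi_\nu=1+s_\nu-w$. For an odd prime $p\nmid lr$, the Euler factor of $Z_k$ is $1+\chi_D(p)\sum p^{-\xi_\nu}$ if $p\nmid D$, and $1-\sum_{\nu\le\nu'}p^{-\xi_\nu-\xi_{\nu'}}$ if $p\mid D$. Hence
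\[Z_k=Y_k\prod_\nu L(\xi_\nu,\chi_D)\prod_{\nu\le\nu'}\zeta(\xi_\nu+\xi_{\nu'})^{-1},\]
where the Euler factors of $Y_k$ at $p\nmid2lr$ are $1+O(p^{-6/5})$ for $\Re\xi_\nu\ge2/5$.

Take $\Re w=\alpha+1/2$ with $\alpha\in\{1/4,3\}$, and move to $\Re s_\nu=\alpha$, so that $\Re\xi_\nu=1/2$. If $p^a\|l$ and $p^\rho\|r$, the Euler factor of $Z_k$ has $O((a+1)^4)$ terms, each of size at most $p^{\rho\Re w}$. Also $1/\zeta$ and its derivatives grow at most like powers of a logarithm on the line $\Re s=1$. Therefore each derivative of $Z_k/\prod\LL(\xi_\nu-\frac12;\psi_D)$ in the variables $\Im s_\nu$ is $\ll r^4l^{1/4}(2+\max|\xi_\nu|)$. By \eqref{Gabor} and the decay of $\gamma$, the expression \eqref{termk} is
\[\ll\frac{r^4l^{1/4}e^{O(h^2+1/h)}\TT}{(|k|X)^{1/2}}\Big(\frac{K_0}{|k|}\Big)^\alpha\iint\frac{\prod_\nu|S(v_\nu+b_\nu,t_\nu+a_\nu;\psi_D)|}{(1+|\mathbf a|+|\mathbf b|)^{A+10}}\,d\mathbf a\,d\mathbf b.\]
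The product is at most $1+\sum_\nu|S(v_\nu+b_\nu,t_\nu+a_\nu)|^4$. Now sum over $l$ and over $K/2<|D|\le K$, with $\alpha=1/4$ if $K\le K_0$ and $\alpha=3$ otherwise.
\end{proof}

\subsection{A fourth moment bound}
Fix $A_0=3000$ and put
\[\Omega(t)=(2+|t|)^{11}\big(\ell^{11/10}+\ell^{15}(2+|t|)^{-A_0}\big).\]
Note that $\Omega(t+a)\ll(1+|a|)^{A_0}\Omega(t)$.

\begin{pro}\label{Li}
For all $K\ge1$ and real $t$ we have $\M(K,t)\ll\Omega(t)(1+K/x^3)^2$.
\end{pro}

\begin{proof}
Write $\TT=3+|t|$, and let $\mathcal B$ be the supremum of the ratio of the two sides. The convexity bound gives $\M(K,t)\ll(K\TT)^{6/5}$. Hence $\mathcal B$ is finite, and the ratio is $O(1)$ unless $K\le x^8$ and $\TT\le x$, which we now assume. Let $v_0=\frac12\log(K\TT)$, and let $E$ and $P_0$ be large constants.

Suppose first that $v\le v_0+E$. Put $P=P_0\TT^3$ and $X=4KP^2$. For a prime $q\in(P,2P]$,
\[S(v,t;\psi_D)=S(v,t;\psi_{Dq^2})+\chi_D(q)q^{-1/2-it}S(v-\log q,t;\psi_D).\]
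The integers $Dq^2$ are distinct, so averaging over $q$ gives
\begin{equation}\label{inflate}
\frac1K\sum_{K/2<|D|\le K}|S(v,t;\psi_D)|^4\ll P\log P\cdot\ex_X|S(v,t)|^4+P^{-2}\M(K,t).
\end{equation}
Apply Lemma \ref{Decomp} with frequencies $t,t,-t,-t$ and $\sigma=1/\ell$. If $P_0$ is large in terms of $E$, then $K_0\le K$. Also $(K_0/X)^{1/2}\ll_E\TT P^{-2}$. Hence
\[\mathcal N\ll_E\TT^2P^{-2}(1+\mathcal B)\Omega(t)(1+K/x^3)^2.\]
In the other terms we use $\zeta(1+s)\ll|s|^{-1}+\log(2+|s|)$ and $1/\zeta(1+s)\ll\log(2+|s|)$. Suppose that $|t|\ge4$ and that $|\Im w|$ and all $|\Im s_\nu-t_\nu|$ are at most $|t|/4$. Then only four zeta factors can be near their pole, namely those joining frequencies of opposite sign. One of them is $O(\ell)$, and the other three integrate to $O((\ell_2\log\TT)^3)$. The integral over $w$ costs a factor $\ell_2$. All remaining cases contribute $O_E(\ell^{15}e^{-c|t|})$. Altogether \eqref{inflate} is
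\begin{equation}\label{shortv}
\ll_E\big(P_0^2+P_0^{-1/2}\mathcal B\big)\Omega(t)(1+K/x^3)^2.
\end{equation}

Now let $v>v_0+E$. The functional equation reads $\LL(i\tau)=(K\TT)^{-i\tau}g_D(\tau)\overline{\LL(i\tau)}$. By Stirling's formula, each derivative of $g_D$ is bounded by a polynomial in $|\tau-t|$, uniformly in $t$ and $D$. So \eqref{Gabor} gives
\[S(v,t)\ll\iint|S(2v_0-v+b,t+a)|(1+|a|+|b|)^{-2A_0}\,da\,db.\]
Apply H\"older's inequality. Use \eqref{shortv} at $t+a$ if $|a|+|b|\le E/2$, and the definition of $\mathcal B$ otherwise. The two cases together yield
\[\mathcal B\le O_E(P_0^2)+\big(O_E(P_0^{-1/2})+O(1/E)\big)\mathcal B.\]
Choosing first $E$ and then $P_0$ large, we get $\mathcal B\ll1$.
\end{proof}

\subsection{Comparison with the model}

\begin{pro}\label{Transfer}
Let $j\in\{2,4\}$ and $1/Q\le h\le\ell^{1/2}$. Suppose that $\max(1,Q^4/h)\le|t_\nu|\le\ell^4$, that exactly half of the $t_\nu$ are positive, and that the $v_\nu$ lie in a subinterval of $[0,\ell/2]$ of length $\ell/5$. Then, for odd $r\le x^{1/10}$,
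\[(\ex_x-\ex)\Big(f(r)\prod_{\nu\le j}S_h(v_\nu,t_\nu)\Big)\ll\frac{e^{O(\omega(r))}}{\sqrt{r_0}}e^{-Q^7/4}+r^4e^{O(h^2+1/h)}\frac{e^{\sum v_\nu/2}}x\TT\max_\nu\Omega(t_\nu).\]
\end{pro}

\begin{proof}
Apply Lemma \ref{Decomp} with $X=x$ and $\sigma=Q^7/\ell$. By Proposition \ref{Li}, $\mathcal N$ is bounded by the second term. It remains to treat the integral over $w$.

Restrict each $s_\nu$ to $|\Im s_\nu-t_\nu|\le|t_\nu|/2$. If $\Im w\ge0$, move the variables with $t_\nu<0$ to $\Re s_\nu=-\sigma+1/\ell$. If $\Im w<0$, move instead those with $t_\nu>0$. No singularity is met. Indeed, the arguments of the zeta functions in the denominator, and of those joining frequencies of opposite sign, keep real part greater than $1$. Every other argument that moves has imaginary part at least $1/2$ in absolute value.

On the discarded ranges and the horizontal segments, the Gaussian saves $e^{-Q^8/20}$ against a loss of $e^{O(Q^7)}$. On the new contours,
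\[|x^{-w}|\,r_0^{\sigma}\prod_\nu|e^{v_\nu s_\nu}|\ll\exp\big(\sigma\ell(-1+\tfrac1{10}+\tfrac25)\big)=e^{-Q^7/2}.\]
The remaining factors contribute $\ell^{O(1)}e^{O(\omega(r))}r_0^{-1/2}$.
\end{proof}

\section{Random Euler products and barrier weights}

\subsection{Mean values of Euler products}
The $k$-th \emph{block} is the set of primes with $e^{k-1}<\log p\le e^k$. Let $\Re s\ge0$, $|s|\le\ell^6$ and $k>k_0$. By the prime number theorem, up to a negligible error,
\begin{equation}\label{PNT}
\sum_{p\text{ in block }k}p^{-1-s}=\int_{e^{k-1}}^{e^k}e^{-su}\frac{du}u=\begin{cases}1+O(|s|e^k),\\O(1/(|s|e^k)).\end{cases}
\end{equation}
Summing over blocks, $\zeta_z(s)=\prod_{p>z}(1-p^{-s})^{-1}$ satisfies
\begin{equation}\label{zetaz}
\zeta_z(1+s)-1\ll\frac1{|s|\log z}\qquad(z_0\le z\le x).
\end{equation}

The next estimates follow by expanding each Euler factor. Take boundedly many $s_\nu$ with $\Re s_\nu\ge0$, and complex numbers $a_p\ll Q^2$. For any finite set of primes $p>z_0$, up to a negligible relative error,
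\begin{multline}\label{Gauss}
\ex\prod_pe^{a_p\X(p)/\sqrt p}\prod_\nu\Big|1-\frac{\X(p)}{p^{1/2+s_\nu}}\Big|^{-2}\\
=\exp\Big(\sum_p\frac{(a_p+2\sum_\nu\Re p^{-s_\nu})^2}{2p}+\sum_{p,\nu}\frac{\Re p^{-2s_\nu}}p\Big).
\end{multline}
If $\Re s_\nu>0$, then
\begin{equation}\label{rough}
\ex\prod_\nu R_z(s_\nu)=(1+O(1/z))\prod_{\nu\le\nu'}\zeta_z(1+s_\nu+s_{\nu'}).
\end{equation}
For fixed real $q$ and $|\Re s|\le1/\log z$ we have $\ex|\LL_z(s)|^q\ll(\log z)^{O_q(1)}$. The exponent may be taken to be $3$ for $q=2$ and $6$ for $q=-4$. Finally, let $0\le\Re s,\Re s'\le1/10$ and $\Delta=|s-it|+|s'-it'|$. Then
\begin{equation}\label{small}
\ex\Big|\frac{\LL_{z_0}(s)\LL_{z_0}(s')}{\LL_{z_0}(it)\LL_{z_0}(it')}\Big|^2=\exp\Big(O\Big(\sum_{p\le z_0}\frac{\min(1,\Delta\log p)}p\Big)\Big)=(1+\lambda\Delta)^{O(1)}.
\end{equation}

\begin{lem}\label{Cov}
Let $z\ge z_0$ and $Q^2\log z\le v,v'\le\ell$. Let $1\le t,t'\le\ell^4$, $h\le\log z$, $h'\le\ell$ and $ht,h't'\ge Q^4$. Up to a negligible error,
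\[\ex\big(S_h(v,t)\overline{S_{h'}(v',t')}\mid z\big)=\int_{1/2}^{\ell^5}\rho_z(\tau)|\LL_z(i\tau)|^2W_{h,v,t}(i\tau)\overline{W_{h',v',t'}(i\tau)}\,d\tau,\]
where $\rho_z(\tau)=\frac1{2\pi}|\zeta_z(1+2i\tau)|^2\prod_{p\le z}(1-1/p)\asymp1/\log z$.
\end{lem}

\begin{proof}
By \eqref{rough}, the left side is, up to a negligible error,
\[\frac1{(2\pi i)^2}\iint\LL_z(s)\LL_z(s')\zeta_z(1+s+s')\zeta_z(1+2s)\zeta_z(1+2s')W_{h,v,t}(s)W_{h',v',-t'}(s')\,ds\,ds',\]
with $\Re s=\Re s'=1/\ell$. Restrict to $|\Im s'+t'|\le t'/2$ and move $s$ to $\Re s=-1/\log z$. The new integral is negligible, since $e^{-v/\log z}\le e^{-Q^2}$. The residue at $s=0$ is negligible, since $ht\ge Q^4$. In the residue at $s=-s'$, move $s'$ to the imaginary axis.
\end{proof}

\subsection{Weights}
Let $z_0\le z\le x$. Consider products $\prod_{2<p\le z}w_p(f(p)/\sqrt p)$, where each $w_p(u)$ is a power series with constant term $1$ which is majorized coefficientwise by $(1-u)^{-2Q^2}$. A \emph{$z$-weight} is an integral $w$ of such products against a complex measure of total variation at most $e^{Q^2}$. Expand it as $\sum_rb_rf(r)$. Its \emph{truncation} $\wt w$ keeps the $r$ with at most $Q^6$ prime factors, counted with multiplicity.

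\begin{lem}\label{Weights}
In the model, $w-\wt w$ is negligible. Let $\Pi$ be a product of boundedly many truncated $z$-weights and of $j\in\{0,2,4\}$ sums $S_h(v_\nu,t_\nu)$ as in Proposition \ref{Transfer}. Then $\ex_x\Pi-\ex\Pi$ is negligible, provided that
\[\ell-\tfrac12\textstyle\sum_\nu v_\nu\ge Q^7\log z+Qh^2.\]
\end{lem}

\begin{proof}
Let $w[u]$ be obtained from $w$ by replacing each $\X(p)$ by $u\X(p)$, where $|u|=3/2$. The $q$-th absolute moment of the factor at $p$ is at most $\exp(O_q(Q^2/\sqrt p))$, and it is $1+O_q(Q^4/p)$ for $p>Q^4$. Hence $\|w[u]\|_q\le e^{O_q(Q^5)}$. Cauchy's estimate gives $\|w-\wt w\|_q\le(2/3)^{Q^6}e^{O_q(Q^5)}$.

Put $V=\ell-\frac12\sum v_\nu$. The product of the weights in $\Pi$ is $\sum b_rf(r)$, over $z$-smooth $r\le e^{O(V/Q)}$. We have $|b_r|\le e^{O(Q^2)}\tau_Z(r)r^{-1/2}$, where $\tau_Z$ is the $Z$-fold divisor function and $Z\ll Q^2$. The same estimates for Euler factors give
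\[\sum_r|b_r|e^{O(\omega(r))}r_0^{-1/2}\le e^{O(Q^5)},\qquad\text{and hence}\qquad\sum_r|b_r|r^4\le e^{O(V/Q)}.\]
Now apply Proposition \ref{Transfer}, or \eqref{orth} if $j=0$.
\end{proof}

\subsection{Barriers}
Let $k_0<k_1\le\ell_2$, $y=\exp(e^{k_1})$ and $m=k_1-k_0$. Thus $m\le Q$ and $e^m=(\log y)/\lambda$. Block indices now run over $(k_0,k_1]$. Put
\[L^*(s)=\frac{\LL_y(s)}{\LL_{z_0}(s)},\qquad Y_k(t)=\sum_{p\text{ in block }k}\frac{f(p)\cos(t\log p)}{\sqrt p}.\]
Let $\xi_k$ be auxiliary independent centred Gaussians of variance $1/Q$. For a Borel set $\mathcal C\subset[-Q,Q]^m$, let $\theta_{\mathcal C}(t)$ be the probability, over the $\xi_k$ only, that $(Y_k(t)+\xi_k)_k\in\mathcal C$.

By Fourier inversion, $\theta_{\mathcal C}(t)$ is an integral of $\exp(i\sum a_kY_k(t))$ against a density bounded by $Q^me^{-|\mathbf a|^2/2Q}$. The range $|\mathbf a|>Q^2$ is negligible. Discarding it leaves a $y$-weight of total variation $e^{O(Q\log Q)}$, and we always discard it before truncating.

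If $a_k\ll1$ are real and $\sum a_ku_k\ge b$ for all $\mathbf u\in\mathcal C$, then Markov's inequality gives
\begin{equation}\label{Chernoff}
\theta_{\mathcal C}(t)\ll\exp\Big(\sum_ka_kY_k(t)-b\Big).
\end{equation}
We bound $1-\theta_{\mathcal C}$ in the same way, by covering the complement of $\mathcal C$ with half-spaces.

Our main barrier is $\theta=\theta_{\mathcal C}$, where $\mathcal C$ is the subset of $[-Q,Q]^m$ defined by
\[\sum_{k'\le k}(u_{k'}-1)\le0\quad\text{for all }k,\qquad\sum_{k'\le k_1}(u_{k'}-1)\ge-1.\]
Let $\mathfrak p$ be the probability that independent Gaussians of mean $1$ and variance $\frac12+\frac1Q$ form a vector in $\mathcal C$. A sequence with non-positive sum has a cyclic shift whose partial sums are all non-positive. Hence $\mathfrak p\gg m^{-3/2}\ge Q^{-3/2}$. Define
\[w(t)=|\LL_{z_0}(it)|^{-2}\theta(t),\qquad\Phi(\tau,t)=e^{-m}|\LL_y(i\tau)|^2w(t).\]

\begin{lem}\label{Barrier}
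Let $1\le t,t'\le\ell^4$.
\begin{itemize}
\item[1.] We have $\ex\theta(t)\ll e^{-m}$.
\item[2.] Let $s,s'$ have real parts in $[0,1/\log y]$ and imaginary parts in $[1/2,\ell^5]$, with $|s'-it|\le2/\log y$. Then
\[\ex|L^*(s)L^*(s')|^2\theta(t)\ll e^{2m}\big(1+\lambda^{-1}\min(\log y,|s-s'|^{-1})\big).\]
\item[3.] Let $|\tau-t|,|\tau'-t'|\le Q^{4-B}/\log y$. Then $\ex\Phi(\tau,t)=\mathfrak p+O(Q^{O(1)-B})$. If also $|t-t'|\ge Q^{-B}$, then $\ex\Phi(\tau,t)\Phi(\tau',t')=\mathfrak p^2+O(Q^{O(1)-B})$.
\end{itemize}
\end{lem}

\begin{proof}
We use \eqref{Gauss} and \eqref{PNT} throughout. Part 1 follows from the bound $\theta(t)\ll\exp(2\sum(Y_k(t)-1))$.

For part 2, choose $k\in[k_0,k_1]$ closest to $-\log|s-s'|$, and use
\[\theta(t)\ll\exp\Big(-2\sum_{k'\le k}(Y_{k'}(t)-1)\Big).\]
A block $k'\le k$ contributes at most $\exp(3+O(e^{k'-k}+e^{-k'}))$. A block $k'>k$ contributes at most $\exp(2+O(e^{k-k'}))$. The product is $O(e^{2m+k-k_0})$.

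For part 3 we prove the second assertion, the first being the same argument with one point. Let $\ep$ stand for any quantity $Q^{O(1)-B}$. By \eqref{small}, the primes up to $z_0$ contribute $1+O(\ep)$. Tilt the law of $\X$ by $|L^*(i\tau)L^*(i\tau')|^2$, whose mean is $e^{2m}(1+O(\ep))$. The blocks remain independent. For $|a|,|a'|\le Q^2$, the tilted characteristic function of $(Y_k(t),Y_k(t'))$ is
\[\exp\big(i(a+a')-(a^2+a'^2)/4\big)+O(\ep).\]
Add independent copies of $\xi_k$ to the two coordinates. By Fourier inversion, the resulting density is uniformly within $O(\ep)$ of that of two independent Gaussians of mean $1$ and variance $\frac12+\frac1Q$. The latter law has mass $1-O(\ep)$ in $[-Q,Q]^2$, so the total variation distance is $O(\ep)$. Summing over the $m\le Q$ blocks, the tilted mean of $\theta(t)\theta(t')$ is $\mathfrak p^2+O(\ep)$.
\end{proof}

\section{Twisted character sums of length below $\sqrt x$}

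In the first two subsections we take $V_0\le V\le\ell/4$ and $k_1=\lfloor\log(V/Q^B)\rfloor$, so that $\log y\asymp V/Q^B$.

\subsection{The main estimate}

\begin{pro}\label{Bulk}
Suppose that either $h=1/Q$ and $Q^5\le T\le\ell^3$, or $h=\lambda^{30}$ and $T=1$. There is an event $\mathcal E=\mathcal E(V,T,h)$ with $\pr_x(\mathcal E)\ll Q^{-4}$ such that, for $V\le v\le\ell/2-V$ and $\eta>0$,
\[\pr_x\Big(\mathcal E^c\cap\Big\{\max_{T\le t\le2T}|S_h(v,t)|\le\eta h\lambda^{-5}\Big\}\Big)\ll\eta+(1+\lambda/h)^{O(1)}Q^{5-B}\frac v{VT}.\]
\end{pro}

\begin{proof}
Put $H=V/Q^2$. We first work in the model, with
\[\T=\int_T^{2T}S_h(v,t)\overline{S_H(v,t)}w(t)\,dt.\]

\emph{The conditional mean.} By Lemma \ref{Cov}, $\ex(\T\mid y)$ differs negligibly from
\[\mu=\pi hHe^m\int_T^{2T}\int_{|\tau-t|\le Q/H}\rho_y(\tau)\Phi(\tau,t)e^{-(h^2+H^2)(\tau-t)^2/4}\,d\tau\,dt,\]
which does not depend on $v$. By Lemma \ref{Barrier},
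\[\mu_0:=\ex\mu\asymp Th\mathfrak p/\lambda,\qquad\ex|\mu-\mu_0|^2\ll Q^{O(1)-B}\mu_0^2\ll Q^{-4}\mu_0^2.\]
For the variance we use part 3 of that lemma when $|t-t'|\ge Q^{-B}$. Otherwise we use part 2, together with \eqref{small} and $\theta(t')\le1$.

\emph{The conditional variance.} Write $S_h$ and $S_H$ as integrals over $s_\nu=1/v+i\tau_\nu$. We may replace $\LL=\LL_yR_y$ by $\LL_yR$, where $R=R_y-1$. Indeed, the integrals of $\LL_yW$ are negligible, as one sees on moving to $\Re s=-1/H$. We may then impose $|\tau_1-t|\le Q/h$ and $|\tau_2-t|\le Q/H$, so that $\tau_\nu\in[T/2,3T]$. Up to a negligible error,
\[\T=\iint\kappa(\tau_1,\tau_2)R(s_1)\overline{R(s_2)}\,d\tau_1\,d\tau_2,\]
where, with these restrictions on $t\in[T,2T]$,
\[\kappa(\tau_1,\tau_2)=\frac{\LL_y(s_1)\overline{\LL_y(s_2)}}{4\pi^2}\int W_{h,v,t}(s_1)\overline{W_{H,v,t}(s_2)}w(t)\,dt.\]

Consider the covariance of $R(s_1)\overline{R(s_2)}$ and $R(s_3)\overline{R(s_4)}$. Write each factor $\zeta_y$ in \eqref{rough} as $1+b_{\nu\nu'}$, and expand. By inclusion and exclusion, the covariance is, up to a negligible error, the sum of $\prod b_{\nu\nu'}$ over certain graphs on $\{1,2,3,4\}$, with loops allowed. These are the graphs which cover every vertex and join $\{1,2\}$ to $\{3,4\}$. Put
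\[\beta(a)=\frac1{(|a|+1/v)\log y},\qquad\beta_{\nu\nu'}=\beta(\tau_\nu-\tau_{\nu'}).\]
By \eqref{zetaz}, the edges $12$, $34$, $13$, $24$ have $b_{\nu\nu'}\ll\beta_{\nu\nu'}$. Every other edge or loop is $O(1/(T\log y))$, and so is $\ll\min(1,\beta_{13},\beta_{24})$. A graph with only one edge other than $12$ and $34$ must contain both $12$ and $34$. The covariance is therefore
\[\ll(1+\beta_{12})(1+\beta_{34})\beta_{13}\beta_{24}+\beta_{12}\beta_{34}(\beta_{13}+\beta_{24}).\]
We have $\int_{|a|\le3T}\beta\ll Q/\log y$, so the inequalities of Young and Cauchy--Schwarz give
\[\ex|\T-\mu|^2\ll\frac{Q^2}{(\log y)^2}\iint\ex|\kappa(\tau_1,\tau_2)|^2(1+\beta_{12}^2)\,d\tau_1\,d\tau_2\]
up to a negligible error. Let $a=\tau_1-\tau_2$. By Minkowski's inequality, \eqref{small} and part 2 of Lemma \ref{Barrier},
\[\ex|\kappa|^2\ll h^2e^{-h^2a^2/3}(1+\lambda|a|)^{O(1)}e^{2m}\big(1+\lambda^{-1}\min(\log y,|a|^{-1})\big).\]
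Since $\int\beta^2\ll v/(\log y)^2$, we conclude that
\[\ex|\T-\mu|^2\ll(1+\lambda/h)^{O(1)}\frac{Q^2Th^2v}{\lambda^3\log y}\ll(1+\lambda/h)^{O(1)}Q^{5-B}\frac v{VT}\mu_0^2.\]

\emph{Passage to characters.} We have
\[S_H(v,t)=\frac H{h\sqrt{\pi(H^2-h^2)}}\int e^{-b^2/(H^2-h^2)}S_h(v+b,t)\,db.\]
Let $\wt S_H$ be the part with $|b|\le QH$, and define $\wt\T$ using $\wt S_H$ and $\wt w$. In the model, $\T-\wt\T$ and $\mu-\wt\mu$ are negligible. By Lemma \ref{Weights}, the two variance bounds hold for $\ex_x|\wt\mu-\mu_0|^2$ and $\ex_x|\wt\T-\wt\mu|^2$. Let $\mathcal E$ be the event $|\wt\mu-\mu_0|>\mu_0/2$. Outside $\mathcal E$ we have $|\wt\T|\ge\mu_0/4$, except on a set whose measure is bounded by the second term of the proposition.

Finally, taking absolute values on the line $\Re s=1/v$ gives $\ex|S_H(v,t)|^2\ll Q^3H$, because
\[\ex\LL(s)\LL(s')\ll|\zeta(1+s+s')\zeta(1+2s)\zeta(1+2s')|.\]
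Also $\ex w(t)^2\ll\lambda^6e^{-m}$. By Cauchy--Schwarz and Lemma \ref{Weights},
\[\ex_x\int_T^{2T}|\wt S_H\wt w|\,dt\ll T(Q^{B+1}\lambda^7)^{1/2}\ll\mu_0\lambda^5/h.\]
If $|\wt\T|\ge\mu_0/4$ and $\max|S_h|\le\eta h\lambda^{-5}$, this integral is at least $\mu_0\lambda^5/(4\eta h)$. By Markov's inequality that event has measure $O(\eta)$.
\end{proof}

\subsection{The frequency zero}

\begin{lem}\label{Zero}
Let $h=\lambda^{30}$. There is an event $\mathcal E_0=\mathcal E_0(V)$ with $\pr_x(\mathcal E_0)\ll1/Q$ such that
\[\ex_x\big(\mathbf 1_{\mathcal E_0^c}|S_h(v,0)|^2\big)\ll h^{7/5}\qquad\big(V\le v\le\min(2QV,\ell/2-V)\big).\]
\end{lem}

\begin{proof}
Let $\theta_0=\theta_{\mathcal C}(0)$, where now $\mathcal C\subset[-Q,Q]^m$ is defined by $\sum_{k'\le k}u_{k'}\le k/8$ for all $k$. By \eqref{Chernoff}, with coefficients $1/8$ for these constraints, and by \eqref{Gauss},
\[\ex(1-\theta_0)\ll\sum_{k>k_0}e^{-k/128}+Qe^{-Q}\ll1/Q.\]
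Let $\mathcal E_0$ be the event $|\wt\theta_0-1|>1/2$. By Lemma \ref{Weights} it has measure $O(1/Q)$.

Let $s=1/v+i\tau$ with $|\tau|\le Q/h$, and choose $k$ with $e^k\asymp\min(\log y,1/|\tau|)$. Use $\theta_0\ll\exp(k/4-2\sum_{k'\le k}Y_{k'}(0))$. In \eqref{Gauss}, block $k'$ then contributes at most $\exp(1+O(e^{-|k-k'|}))$. Hence
\[\ex\theta_0|\LL_y(s)|^2\ll\lambda^3e^m|\tau|^{-1/4}.\]
With $R$ and $\beta$ as in the last proof, \eqref{rough} gives
\[\ex R(s_1)\overline{R(s_2)}\ll(v/\log y)^2\beta(\tau_1-\tau_2)+\beta(\tau_1)\beta(\tau_2).\]
As $v/\log y\ll Q^{B+1}$, this kernel has operator norm $O(\lambda^2/\log y)$ on $L^2[-1,1]$. Therefore
\[\ex|\theta_0S_h(v,0)|^2\ll\lambda^4h^2\int|\tau|^{-1/4}e^{-h^2\tau^2/2}\,d\tau\ll\lambda^4h^{5/4}\le h^{7/5}.\]
The same bound holds for $\ex_x|\wt\theta_0S_h(v,0)|^2$. Indeed, the terms of $S_h$ with $\log n>v+V/10$ contribute at most $e^{O(v)-V^2/200h^2}$, which is negligible. The other terms involve only integers below $xe^{-V}$, to which \eqref{orth} applies.
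\end{proof}

\subsection{Very short sums}

\begin{lem}\label{Short}
Let $h=1/Q$, $T=Q^{3000B}$ and $2\log T\le v_0\le T^{1/10}$. There is $v\in[v_0,v_0+1]$ such that
\[\pr_x\Big(\max_{T^2/2\le t\le2T^2}|S_h(v,t)|\le\ell^{-10}\Big)\ll T^{-2/5}.\]
\end{lem}

\begin{proof}
Let $q$ run over the primes with $|\log q-v|\le h$. By the pigeonhole principle we can choose $v$ so that
\[\mu_0:=\sum_qq^{-1}e^{-(\log q-v)^2/h^2}\gg h/v\gg T^{-1/5}.\]
Put $N=e^v$ and $P(t)=\sum_qf(q)q^{-1/2+it}$. Then
\begin{align*}
\T&:=\int S_h(v,t)P(t)e^{-(t-T^2)^2/4T^2}\frac{dt}{2\sqrt\pi T}\\
&=\sum_{q,n}\frac{f(q)c(n)}{\sqrt{qn}}e^{-(\log n-v)^2/h^2}(q/n)^{iT^2}e^{-T^2\log^2(n/q)}.
\end{align*}
The terms with $|\log(n/q)|>T^{-9/10}$ are negligible. By \eqref{orth}, the mean square of the rest may be computed in the model. The terms $n=q$ differ from $\mu_0$ by a quantity of mean square $O(1/N)$.

Two other terms $(q,n)$ and $(q',n')$ are orthogonal unless $(q',n')=(n,q)$, or $q=q'$ and $nn'$ is a square or twice a square. There are $O(Nv\cdot NT^{-9/10})$ such pairs. Hence $\ex_x|\T-\mu_0|^2\ll T^{-4/5}$, and $|\T|\ge\mu_0/2$ outside a set of measure $O(T^{-2/5})$. The range $t\notin[T^2/2,2T^2]$ contributes negligibly to $\T$, and $\ex_x|P(t)|\ll1$. The lemma follows from Markov's inequality.
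\end{proof}

\section{Twisted character sums of length close to $\sqrt x$}

Throughout this section $J=\lfloor\ell^{1/200}\rfloor$ and $\ell/3\le v\le\ell/2-\frac7{10}\ell_2$.

\begin{pro}\label{Centre}
There is an absolute constant $c>0$ such that
\[\pr_x\Big(\max_{1\le j\le J}|S(v,jJ)|\le\ell^{-10}\Big)\ll\ell^{-c}.\]
\end{pro}

The statement does not involve $Q$. In its proof we therefore take $Q=\ell_2$, so that $\lambda=\ell^{o(1)}$. We begin with uniform integrability.

\begin{lem}\label{UI}
There is an absolute constant $c_1>0$ such that, for $J\le t\le J^2$,
\[\ex_x\max\big(|S(v,t)|^2-J^{1/4},0\big)\ll\ell^{-c_1}.\]
\end{lem}

\begin{proof}
Let $q\ge24$ be a large even integer, and let $\delta>0$ be small in terms of $q$. Choose
\[\log y=e^{k_1}\asymp\ell^{1-3\delta^3},\qquad\log z_1=\ell^{1-2\delta^3},\qquad\log z_2=\ell^{1-\delta^3}.\]
Let $\vartheta=\theta_{\mathcal C}$, where $\mathcal C\subset[-Q,Q]^m$ is defined by $|\sum_{k'\le k}(u_{k'}-1)|\le\delta\ell_2$ for all $k$. Let $\phi$ be smooth, equal to $1$ on $[v-\ell/20,v-\frac12\log z_1]$ and supported in $[v-\ell/10,v-\frac14\log z_1]$, with $\phi^{(n)}\ll_n(\log z_1)^{-n}$. Put
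\[M(\tau)=1-\prod_{z_1<p\le z_2}\Big(1-\frac{f(p)}{p^{1/2+i\tau}}\Big),\qquad\mathcal A(\tau)=\frac1{\sqrt\pi}\int\phi(b)S(b,\tau)\,db.\]
With $W(\tau)=W_{1,v,t}(i\tau)$ and $I=[t-Q,t+Q]$, define
\[S^*=\frac1{2\pi}\int_IW(\tau)\wt M(\tau)\wt\vartheta(\tau)^3\mathcal A(\tau)\,d\tau.\]
We shall prove that
\begin{equation}\label{UItwo}
\ex_x|S(v,t)-S^*|^2\ll\ell^{-\delta^3/2},\qquad\ex_x|S^*|^3\ll\ell^{3/q+O_q(\delta)}.
\end{equation}
The last bound is at most $J^{1/16}$ for suitable $q$ and $\delta$. The lemma then follows from
\[\max(|S|^2-J^{1/4},0)\ll|S-S^*|^2+J^{-1/8}|S^*|^3.\]

\emph{The first bound.} By Lemma \ref{Weights} with $j=2$ we may work in the model. Let
\[\K(a)=\frac{e^{-a^2/4}}{2\pi}\int\phi(b)e^{iab}\,db\ll_A\ell(1+|a|\log z_1)^{-A}.\]
Thus $\|\K\|_1\ll\ell^{2\delta^3}$, and the range $|a|>1/\log y$ is negligible. By Lemma \ref{Cov} with $z=z_2$, up to a negligible error,
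\[\ex|S-S^*|^2=\ex\int\rho_{z_2}(\sigma)|\LL_{z_2}(i\sigma)|^2\big|W(\sigma)-\big(\K*(WM\vartheta^3)\big)(\sigma)\big|^2\,d\sigma.\]
Convolution with $\K$ multiplies $e^{ib_0\tau}$ by $\pi^{-1/2}\int\phi(b)e^{-(b-b_0)^2}db$. We have $W(\tau)=\int e^{-(b-v)^2}e^{ib(\tau-t)}db$, and $\wt M$ involves only $r^{-i\tau}$ with $z_1<r\le z_2^{Q^6}$. Hence $\K*(WM)-WM$ is negligible. So the expression inside the last modulus may be replaced by
\[W(1-M)+\K*\big(WM(1-\vartheta^3)\big).\]
Since $\LL_{z_2}(1-M)=\LL_{z_1}$, the first term contributes $\ell^{o(1)}\log z_1/\log z_2=\ell^{-\delta^3+o(1)}$.

For the second term, let $|\sigma-\tau|\le1/\log y$. Bound $1-\vartheta$ by \eqref{Chernoff}, with coefficients $\pm\delta$ for the constraints on partial sums. Then \eqref{Gauss} gives
\[\ex|L^*(i\sigma)|^2(1-\vartheta(\tau))\ll Qe^m\big(e^{\delta^2m/4}\ell^{-\delta^2}+e^{-Q}\big)\ll\ell^{1-\delta^2/2}.\]
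The primes outside $(z_0,y]$, including those in $M$, contribute $\ell^{O(\delta^3)}$. By Cauchy--Schwarz the second term contributes $\ell^{O(\delta^3)-\delta^2/2}$, which is acceptable.

\emph{The second bound.} Let $1/p=3/4-1/q$, so that $2<2p<4$. H\"older's inequality gives
\begin{equation}\label{Holder}
S^*\ll\Big(\int_I|\wt\vartheta\mathcal A|^4\Big)^{1/4}\Big(\int_I|\wt M|^q\Big)^{1/q}\Big(\int_I\big(|\wt\vartheta|^2+|\wt\vartheta|^4\big)\Big)^{1/p}.
\end{equation}
We estimate the means of the first two integrals and the $24$th moment of the third. Lemma \ref{Weights} lets us do so in the model. For the first integral this is because $b\le\ell/2-\frac14\log z_1$ on the support of $\phi$, and $\log z_1\gg\ell^{\delta^3}\log y$.

Write $\mathcal A(\tau)$ as an integral of $\LL(s)$ over $\Re s=1/\ell$. Its kernel obeys the same bound as $\K$. For $|s-i\tau|\le2/\log y$, use $\vartheta(\tau)\ll\ell^{2\delta}\exp(-2\sum(Y_k(\tau)-1))$. With \eqref{Gauss} and \eqref{rough} this gives $\ex\vartheta(\tau)|\LL(s)|^4\ll\ell^{3+O(\delta)}$. So the first integral has mean $O(\ell^{3+O(\delta)})$. The second has mean $O(\ell^{O_q(\delta)})$.

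For the third, let $\tau_1\le\dots\le\tau_{24}$ lie in $I$. Put $k(1)=k_0$. For $\nu>1$ let $k(\nu)\in[k_0,k_1]$ be closest to $-\log(\tau_\nu-\tau_{\nu-1})$. Use
\[\vartheta(\tau_\nu)\ll\ell^{4\delta}\exp\Big(2\sum_{k>k(\nu)}(Y_k(\tau_\nu)-1)\Big).\]
By \eqref{PNT}, the cross terms in \eqref{Gauss} sum to $O(1)$. Hence
\[\ex\prod_\nu\vartheta(\tau_\nu)\ll\ell^{O(\delta)}\prod_\nu e^{k(\nu)-k_1}\ll\ell^{-24+O(\delta)}\prod_{\nu>1}\min\Big(\ell,\frac1{\tau_\nu-\tau_{\nu-1}}\Big).\]
So the third integral has $24$th moment $O(\ell^{-24+O(\delta)})$. Since $\frac14+\frac1{24}+\frac1{24}=\frac13$, it follows from \eqref{Holder} that $(\ex_x|S^*|^3)^{1/3}\ll\ell^{3/4-1/p+O_q(\delta)}$. This proves \eqref{UItwo}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Centre}]
Let $U_j=|S(v,jJ)|^2$. By Lemma \ref{Cov}, $\ex(U_j\mid z_0)$ differs negligibly from
\[\mu_j=\pi\int_{1/2}^{\ell^5}\rho_{z_0}(\tau)|\wt\LL_{z_0}(i\tau)|^2e^{-(\tau-jJ)^2/2}\,d\tau\ge0.\]
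Let $j\ne k$. Write $U_j$ and $U_k$ as integrals over $s_1,s_2$ and $s_3,s_4$, with real parts $1/\ell$ and imaginary parts within $Q$ of $\pm jJ$ and $\pm kJ$. In \eqref{rough} with $z=z_0$, the four factors joining the two pairs are $1+O(1/J)$. So the covariance of the factors $R_{z_0}$ is
\[\ll J^{-1}\big(1+|s_1+s_2|^{-1}\big)\big(1+|s_3+s_4|^{-1}\big).\]
Integrating gives $\ex(U_j-\mu_j)(U_k-\mu_k)\ll\ell^{o(1)}/J$.

The same bound holds for $\ex_x$. For the term $U_jU_k$ we use Proposition \ref{Transfer} with $r=1$, whose error is $O(\ell^{-7/5}J^{24}\ell^{11/10})=O(1/J)$. The other terms contain at most two sums $S$, and Lemma \ref{Weights} applies.

Let $U_j'=\min(U_j,J^{1/4})$ and $U_j''=U_j-U_j'$. Since $U_j'U_k'\le U_jU_k$,
\[(U_j'-\mu_j)(U_k'-\mu_k)\le(U_j-\mu_j)(U_k-\mu_k)+U_j''\mu_k+U_k''\mu_j.\]
We have $\ex_xU_j''\ll\ell^{-c_1}$ by Lemma \ref{UI}, and $\ex_xU_j^2\ll\ell^{O(1)}$ by Proposition \ref{Transfer}. Each fixed moment of $\mu_k$ is at most $\ell^{o(1)}$. H\"older's inequality thus gives $\ex_xU_j''\mu_k\ll\ell^{-c_1/2}$. The terms $j=k$ are $O(J^{1/2})$. Hence, for some small $c>0$,
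\begin{equation}\label{WLLN}
\ex_x\Big(\frac1J\sum_{j\le J}(U_j'-\mu_j)\Big)^2\ll\ell^{-5c}.
\end{equation}

It remains to bound $\mu_j$ from below. Let $P(\tau)$ be the truncation of $1/\LL_{z_0}(i\tau)$. With integrals over $|\tau-jJ|\le1$,
\[\mu_j\int|P|^2\gg\frac1\lambda\Big|\int\wt\LL_{z_0}P\Big|^2.\]
By Lemma \ref{Weights}, $\ex_x|\wt\LL_{z_0}P-1|^2$ is negligible and $\ex_x|P|^2\le\ell^{o(1)}$. Hence $\pr_x(\mu_j\le\ell^{-2c})\ll\ell^{-c}$. By Markov's inequality, $J^{-1}\sum\mu_j\ge\ell^{-2c}/2$ outside a set of measure $O(\ell^{-c})$. The proposition now follows from \eqref{WLLN}.
\end{proof}

\section{Real zeros of Fekete polynomials: Proof of Theorems \ref{Main} and \ref{Local}}

\subsection{From zeros to twisted sums}
Jutila \cite{Jut} (see also \cite[Lemma 3.3]{KLM}) proved that, for all $N\ge1$,
\[\sum_{|D|\le x}\Big|\sum_{n\le N}\chi_D(n)\Big|^2\ll xN\ell^8.\]
Use this for $N\le x^2$ and the trivial bound $x$ for longer sums. Then $\int_1^\infty|\sum_{n\le N}\chi_D(n)|N^{-3/2}dN$ has mean $O(\ell^5)$. By partial summation, after discarding $O(x/Q)$ discriminants, we may assume from now on that
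\begin{equation}\label{good}
x/Q<|D|\le x,\qquad|L(\tfrac12+i\tau,\chi_D)|\le\ell^6(1+|\tau|)\quad(\tau\in\mathbb R).
\end{equation}
For $z=\exp(-e^{-u})$ put
\[G^+(u)=e^{-u/2}\frac{F_D(z)}{1-z^{|D|}}=\frac1{2\pi}\int\Gamma(\tfrac12+i\tau)L(\tfrac12+i\tau,\chi_D)e^{i\tau u}\,d\tau,\]
and let $G^-(u)=G^+(\ell-u)$. These functions are holomorphic for $|\Im u|<\pi/2$, where
\begin{equation}\label{Gbound}
G^\pm(u)\ll\ell^6(\pi/2-|\Im u|)^{-2}.
\end{equation}
Let $n^\pm(u)$ be the number of zeros of $G^\pm$ in $[u,u+1]$. Let $\mathfrak a=0$ if $D>0$ and $\mathfrak a=1$ if $D<0$.

There are no zeros with $0<z<1/2$, since there $F_D(z)\ge z-z^2/(1-z)>0$. For $z\ge1/2$ we have $u>0$ and $u=-\log(1-z)+O(1)$. There is at most one zero with $u>\ell$. Indeed, by Poisson summation $G^+(u)$ is a positive multiple of
\[\sum_{n\ge1}\frac{\chi_D(n)n^{\mathfrak a}}{n^2+b^2},\qquad b=\frac{|D|e^{-u}}{2\pi}<\frac1{2\pi}.\]
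The term $n=1$ dominates this series if $\mathfrak a=0$, and dominates its derivative in $b^2$ if $\mathfrak a=1$. It therefore suffices to study $G^+$ and $G^-$ on $[0,\ell/2]$.

Write $G^\pm(u)=\frac1{2\pi}\int\widehat G^\pm(\tau)e^{i\tau u}d\tau$. By the functional equation, $\LL(i\tau)=\mathfrak m^\pm(\tau)\widehat G^\pm(\tau)$ with the entire functions
\[\mathfrak m^+(\tau)=\frac{e_D(i\tau)}{\Gamma(\frac12+i\tau)},\qquad\mathfrak m^-(\tau)=\sqrt{\frac2\pi}\,e_D(i\tau)\Big(\frac{2\pi x}{|D|}\Big)^{i\tau}\cos\Big(\frac\pi2\big(\tfrac12-\mathfrak a-i\tau\big)\Big).\]
Hence, for $0\le\varphi<\pi/2$,
\begin{equation}\label{kernel}
\begin{aligned}
S_h(v,t)&=\int G^\pm(u-i\varphi)\K(u)\,du,\\
\K(u)&=\frac1{2\pi}\int\mathfrak m^\pm(\tau)W_{h,v,t}(i\tau)e^{-\varphi\tau-iu\tau}\,d\tau.
\end{aligned}
\end{equation}
Put $\epsilon_+=1$ and $\epsilon_-=0$.

\begin{lem}\label{Hole}
Let $1/Q\le h\le1$ and $Q^5\le t\le\ell^4$. Put $u_1=v-\epsilon_\pm\log t$, and let $|u_0-u_1|\le\ell_2$. If
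\[n^\pm(u_0)\ge Q^3t\exp\big(30h\sqrt{\ell_2}+|u_0-u_1|\big),\]
then $|S_h(v,t)|\le\ell^{-10}$.
\end{lem}

\begin{proof}
Take $\varphi=\pi/2-1/t$ in \eqref{kernel}, and move the integral defining $\K$ to $\Im\tau=\beta$, where $|\beta|\le\sqrt{\ell_2}/h$. For real $\tau$ with $|\tau-t|\le t/2$, Stirling's formula gives
\[\mathfrak m^\pm(\tau+i\beta)e^{-\varphi\tau}\ll(C_0Q)^{|\beta|}t^{\epsilon_\pm\beta},\]
with $C_0$ absolute. For other $\tau$ we lose a further factor $e^{O(|\tau-t|)}$, which the Gaussian absorbs because $h^2t\ge Q^3$. Thus
\[\K(u)\ll(C_0Q)^{|\beta|}\exp\big(h^2\beta^2/4+\beta(u-u_1)\big).\]
Let $\rho=\log(C_0Q)+30h\sqrt{\ell_2}$. Taking $\beta=\pm\sqrt{\ell_2}/h$ and using \eqref{Gbound}, we see that the range $|u-u_1|>\rho$ contributes $O(\ell^{-15})$ to $S_h(v,t)$.

In the remaining range $\K(u)\ll1$. The function $G^\pm$ is $O(\ell^{14})$ in the strip $|\Im u|<\pi/2-1/(2t)=:\pi/(2\alpha)$, where $\alpha=1+O(1/t)$. The Blaschke factor of this strip at a real zero $u'$ is $\tanh(\alpha(u-u')/2)$. For real $u$,
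\[\Big|\tanh\frac{\alpha(u-i\varphi-u')}2\Big|^2\le1-\frac{\cos\alpha\varphi}{\cosh\alpha(u-u')},\qquad\cos\alpha\varphi\gg\frac1t.\]
By the maximum principle, for $|u-u_1|\le\rho$,
\[G^\pm(u-i\varphi)\ll\ell^{14}\exp\big(-c\,n^\pm(u_0)t^{-1}e^{-\rho-|u_0-u_1|}\big)\le\ell^{14}e^{-c'Q^2},\]
which is negligible.
\end{proof}

\begin{lem}\label{Sign}
Let $h=\lambda^{30}$ and $2V_0\le v\le\ell/2-\ell/Q$. For all but $O(x/Q)$ discriminants, $G^\pm$ changes sign in $[v-Q^2h,v+Q^2h]$.
\end{lem}

\begin{proof}
Take $\varphi=0$ and $t\in[1,2]$ in \eqref{kernel}. Moving the contour gives $\K(u)\ll\exp(h^2\beta^2/4+\beta(u-v))$ for $|\beta|\le2Q^2/h$. So $\K(u)\ll e^{-(u-v)^2/h^2}$ on the stated interval, and $\K(u)\ll e^{-|u-v|/h}$ everywhere. Suppose that $G^\pm$ does not change sign on the interval. By \eqref{Gbound},
\[S_h(v,t)\ll1+\Big|\int G^\pm(u)e^{-(u-v)^2/4h^2}\,du\Big|.\]
The last integral equals $\int\K_0(b)S_h(v+b,0)\,db$, where
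\[\int\K_0(b)e^{ib\tau}\,db=\frac{2e^{-3h^2\tau^2/4}}{\mathfrak m^\pm(\tau)}.\]
Since $1/\mathfrak m^\pm$ is holomorphic and bounded for $|\Im\tau|\le1/h$, we have $\K_0(b)\ll h^{-1}e^{-|b|/h}$. Also $S_h(v+b,0)\ll\ell^6$ by \eqref{good}. Therefore
\[\max_{1\le t\le2}|S_h(v,t)|\ll1+\frac1h\int_{|b|\le Q^2h}|S_h(v+b,0)|e^{-|b|/h}\,db.\]
Take $V=\frac12\min(v,\ell/Q)$, so that $v\le QV$. By Proposition \ref{Bulk} with $\eta=1/Q$, the left side exceeds $h^{4/5}$ outside a set of measure $O(1/Q)$. By Lemma \ref{Zero} and Markov's inequality, the right side is at most $h^{3/4}$ outside such a set. These bounds are incompatible.
\end{proof}

\subsection{The lower bounds}
Up to $O(1)$ at its ends, the interval $I$ of Theorem \ref{Local} corresponds to a subinterval of $[0,\ell/2-\ell/Q]$ for $G^+$ or for $G^-$. This subinterval contains $\gg|I|/(Q^2\lambda^{30})$ disjoint intervals to which Lemma \ref{Sign} applies. By Markov's inequality, for all but $O(x/Q)$ discriminants at least half of them contain a sign change. This proves the lower bound in Theorem \ref{Local}. The choice $I=[0,\ell/4]$ gives the lower bound in Theorem \ref{Main}.

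\subsection{The upper bounds}
We bound $n^\pm(u)$ for the integers $u\in[0,\ell/2]$, in three ranges. Let $\Delta(u)=\min(u,\ell/2-u)$. The exponents $C_1,C_2$ below depend only on $B$.

\emph{The range $u<2V_0$.} Let $T=Q^{3000B}$, and apply Lemma \ref{Short} with $v_0=u+2\log T$. By Lemma \ref{Hole}, $n^\pm(u)\le T^5$ outside a set of measure $O(T^{-2/5})$. So, with $O(x/Q)$ exceptions, this range contains $O(T^6)$ zeros.

\emph{The range $u>\ell/2-2V_0$.} Apply Proposition \ref{Centre} with $v=u-\frac7{10}\ell_2$, and Lemma \ref{Hole} with $h=1$. Since
\[Q^3J^4\ell^{7/10}e^{30\sqrt{\ell_2}}\le\ell^{3/4},\]
we get $n^\pm(u)\le\ell^{3/4}$ outside a set of measure $O(\ell^{-c})$. As $C$ is large, $V_0\ell^{-c}\le1/Q$ and $V_0\le\ell^{1/4}$. So, with $O(x/Q)$ exceptions, this range contains $O(\ell)$ zeros. It does not occur in Theorem \ref{Local}.

\emph{The range $\Delta(u)\ge2V_0$.} Let $h=1/Q$. Let $V$ run over the numbers $2^iV_0\le\ell/4$, and $T$ over the numbers $2^iQ^5\le\ell^3$, with $i\ge0$. Discard the $O(Q^2)$ events $\mathcal E(V,T,h)$ of Proposition \ref{Bulk}. Their total measure is $O(Q^{-2})$.

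Given $u$ and $T$, choose $V$ with $2V\le\Delta(u)<4V$, and put $v=u+\epsilon_\pm\log T$. If $n^\pm(u)\ge Q^4T$, then Lemma \ref{Hole} gives $|S_h(v,t)|\le\ell^{-10}$ for all $t\in[T,2T]$. By Proposition \ref{Bulk} with $\eta=\ell^{-5}$, the number of remaining discriminants with $n^\pm(u)\ge Q^4T$ is
\begin{equation}\label{tail}
\ll\frac{xQ^{C_1}u}{\Delta(u)T}.
\end{equation}
Use this first with the largest $T$. After discarding $O(x/Q)$ more discriminants, we may assume that $n^\pm(u)\le Q^4\ell^3$ throughout the range. Summing \eqref{tail} over $T$ then gives
\[\sum_Dn^\pm(u)\ll\frac{xQ^{C_2}u}{\Delta(u)},\]
where $D$ runs over the discriminants not discarded.

The sum of $u/\Delta(u)$ over the whole range is $O(\ell\ell_2)$. Over the part corresponding to $I$ it is $O(Q|I|)$, because there $u/\Delta(u)\ll Q$. Markov's inequality now gives the upper bounds in Theorems \ref{Main} and \ref{Local}. \qed

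\end{document}
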